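\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\vol}{vol}

\title[Rigidity for sparse semigroups]{Rigidity of measures on \(\T\) invariant under a multiplicative semigroup of subpolynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent
For $n\in\N$ let $T_n$ be the map $y\mapsto ny$ of the torus $\T=\R/\Z$. Furstenberg \cite{F} showed in 1967 that no infinite proper closed subset of $\T$ is invariant under both $T_2$ and $T_3$. The corresponding question for measures is open.
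\vspace{2mm}

\noindent
\textbf{Problem} (Furstenberg): \textit{Let $\Sigma\subset\N$ be a multiplicative semigroup containing two multiplicatively independent integers. Must an ergodic $\Sigma$-invariant Borel probability measure on $\T$ be finitely supported or Lebesgue?}
\vspace{2mm}

\noindent
Let us call $\Sigma$ \emph{rigid} if the answer is yes. Rudolph \cite{R} and Johnson \cite{J} settled the case of positive entropy. The effective and invariance-free forms of their theorem \cite{BLMV,BJ} also need entropy. In zero entropy, Hochman \cite{Hoc} recently obtained density of typical orbits, but this does not classify the measures. Einsiedler and Fish \cite{EF} removed the entropy assumption for semigroups of polynomial growth.

\begin{theorem}[Einsiedler--Fish]\label{EF}
If there is $\alpha>0$ with $\#(\Sigma\cap[1,N])\ge N^\alpha$ for all large $N$, then $\Sigma$ is rigid.
\end{theorem}

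Huang \cite{Hu}, who points out an earlier result of this kind by Sataev \cite{S}, constructed special semigroups of barely more than polylogarithmic growth for which the conclusion holds among $T_p$-ergodic measures. They are generated by $p$ and by numbers of the form $p^j+1$. To our knowledge, polynomial growth has remained the weakest growth condition known to imply rigidity. We replace it by a much weaker one.

\begin{theorem}\label{main}
Let $\theta>0$ and let $\Sigma\subset\N$ be a multiplicative semigroup with
\begin{equation}\label{growth}
\#(\Sigma\cap[1,N])\ge\exp\big((\log N)^\theta\big)
\end{equation}
for all large $N$. Then every ergodic $\Sigma$-invariant Borel probability measure on $\T$ is finitely supported or is Lebesgue measure.
\end{theorem}

Thus the hypothesis of Theorem \ref{EF} is relaxed to
\[
\liminf_{N\to\infty}\frac{\log\log\#(\Sigma\cap[1,N])}{\log\log N}>0 .
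\]
For coprime generators we come much closer to the finitely generated case.

\begin{theorem}\label{coprime}
Suppose that the semigroup $\Sigma$ contains pairwise coprime integers $q_1,q_2,\ldots\ge2$ with
\begin{equation}\label{sparse}
q_i\le\exp\exp\big(i^{1/10}\big)\quad\text{for all large } i .
\end{equation}
Then $\Sigma$ is rigid.
\end{theorem}

In particular, any set of primes with at least $(\log\log N)^{10}$ members in $[1,N]$, for all large $N$, generates a rigid semigroup. Such a semigroup may have only $\exp(O((\log\log N)^{11}))$ elements in $[1,N]$. For a finitely generated semigroup the count is $\exp(O(\log\log N))$, and we do not settle that case.

As in \cite{EF}, the size of $\Sigma$ gives a lower bound for the information carried by a non-atomic invariant measure $\mu$ at a small scale. Here that bound is far too weak to give positive entropy, and we do not use the Rudolph--Johnson theorem. Instead we prove an incompatible upper bound. Like Rudolph and Host \cite{Hos}, we look at the conditional measures of $\mu$ on the fibres of maps $T_M$. If $M=M_1\cdots M_t$ with pairwise coprime factors, such a fibre is a product of $t$ cyclic groups. A non-zero Fourier coefficient of $\mu$ prevents the typical points of the fibre from containing a cube of large dimension, and this forces the information to grow very slowly.

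\section{Main ingredients}

Apart from the mean ergodic theorem, the spectral theorem and standard properties of entropy, we use only the following special case of the pointwise ergodic theorem of \cite{L}.

\begin{theorem}[Lindenstrauss]\label{pointwise}
Let a countable abelian group act by measure preserving maps on a probability space, and let $(\Theta_n)$ be a F\o lner sequence with $\#\bigcup_{i<n}\Theta_i^{-1}\Theta_n=O(\#\Theta_n)$. Then the averages over $\Theta_n$ of any integrable function converge almost everywhere.
\end{theorem}

We write $e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\Z$. Let $v$ run over the places of $\Q$. For a finitely supported real vector $g=(g_v)$ put $|g|=\sum_vg_v$ (a signed sum) and $h(g)=\sum_vg_v^+$. For $\gamma\in\Q_{>0}$ put $\ell(\gamma)=(\log|\gamma|_v)_v$ and $h(\gamma)=h(\ell(\gamma))$. Then $|\ell(\gamma)|=0$, and $h(a/b)=\log\max(a,b)$ for a reduced fraction. On vectors with $|g|=0$, the function $h$ is a norm.

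Let $X=\operatorname{Hom}(\Q,\T)$. This is a compact group, on which $\Q_{>0}$ acts by $(\gamma x)(c)=x(\gamma c)$.

\begin{definition}
A \textbf{window} is a pair $W=(c,N)$ with $c\in\Q_{>0}$ and $N>0$ real. We identify it with the vector $W_p=\log|c|_p$, $W_\infty=\log(cN)$. Its \textbf{size} is $|W|=\log N$. A point $z\in X$ is \textbf{small on} $W$ if $\|z(c)\|\le1/(4N)$.
\end{definition}

One may picture $W$ as the progression $\{nc:|n|\le N\}$. Windows are ordered coordinatewise, with join $\vee$ and meet $\wedge$. For coprime $a,b\in\N$,
\begin{equation}\label{lattice}
\begin{split}
(ca,N)\vee(cb,N')&=(c,\max(aN,bN')),\\
(ca,N)\wedge(cb,N')&=(cab,\min(N/b,N'/a)).
\end{split}
\end{equation}
Two windows \emph{overlap} if their meet has size at least $0$. We put $\gamma W=(\gamma c,N)=W+\ell(\gamma)$.

Let $\xi_W$ be the partition of $X$ according to which of the $\lceil4N\rceil$ equal half-open subintervals of $[0,1)$ contains $x(c)$. Given a Borel probability measure $\PP$ on $X$, let $I(\xi)(x)=-\log\PP(\xi(x))$ be the information function of a partition $\xi$, and let $I_W=I(\xi_W)$.

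\begin{lemma}\label{basic}
Let $W,W'$ be overlapping windows.

\textnormal{(a)} A point that is small on $W$ is small on every window below $W$. A point that is small on $W$ and $W'$ is small on $W\vee W'$.

\textnormal{(b)} For $s>0$, with probability at least $1-13e^{-s/4}$,
\[
I_{W\wedge W'}\le\min(I_W,I_{W'})+s,\qquad
I_{W\vee W'}+I_{W\wedge W'}\le I_W+I_{W'}+s .
\]
\end{lemma}

\begin{proof}
(a) The first claim is immediate. For the second, write $W,W'$ as in \eqref{lattice}, so that $b\le N$ and $a\le N'$. Lift $z(ca)$ and $z(cb)$ to reals $y,y'$ of modulus at most $1/(4N)$ and $1/(4N')$. The numbers $by$ and $ay'$ are congruent modulo $1$ and have modulus at most $1/4$, so they are equal. Then $z(c)-y/a$ is killed by both $a$ and $b$. Hence $z(c)=y/a=y'/b$, as required.

(b) Let $\alpha,\alpha',\eta,\omega$ be the partitions attached to $W$, $W'$, $W\wedge W'$, $W\vee W'$. If $|U|\ge0$, differences within an atom of $\xi_U$ are small on $U$, and a set whose differences are small on $U$ meets at most four atoms of $\xi_U$. So, by (a), refining $\alpha$ or $\alpha'$ by $\eta$, or $\alpha\vee\alpha'$ by $\omega$, splits each atom into at most four pieces. Each of these three refinements raises the information by more than $s/4$ with probability at most $4e^{-s/4}$. Also, the exponential of
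\[
I(\alpha\vee\alpha'\vee\eta)+I(\eta)-I(\alpha\vee\eta)-I(\alpha'\vee\eta)
\]
has mean at most $1$, so this quantity exceeds $s/4$ with probability at most $e^{-s/4}$. Outside these four events both inequalities hold.
\end{proof}

The next lemma enlarges windows. It rests on the principle, familiar from the work of Rogers and Shephard \cite{RS}, that translates of a simplex of high dimension pack very badly.

\begin{lemma}\label{packing}
Let $\gamma_1,\ldots,\gamma_K\in\Q_{>0}$ be multiplicatively independent, where $K$ exceeds an absolute constant $K_0$. Let $\Lambda$ be the group they generate, $V$ the real span of $\ell(\Lambda)$, and $L=\sum h(\gamma_i)$. Let $d$ be the number of non-zero functionals $g\mapsto g_v$ on $V$, counted up to positive scalars. Let $W$ be a window of size $m\ge2L$, and let $\Phi$ be either
\[
\{\beta\in\Lambda:h(\beta)\le2^Km\}\quad\text{or}\quad
\Big\{\prod\gamma_i^{e_i}:0\le e_i\le N_i\Big\},
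\]
where all $N_i\ge L^{3K}m$. Given $\mathcal B\subset\Phi$, let $\U_0=\{\beta W:\beta\in\mathcal B\}$, and let $\U_l$ consist of the joins of at most $d$ pairwise overlapping members of $\U_{l-1}$.

If $\delta\in\Lambda$ and $h(\delta)\le1.05^Km$, then for all but $e^{-K/30}\#\Phi$ of the elements $\beta\in\mathcal B$ the window $\beta(W\vee\delta W)$ lies below a member of $\U_K$.
\end{lemma}

\begin{proof}
For a non-empty compact $D\subset V$ put $\widehat D=(\max_{g\in D}g_v)_v$. This operation is additive under Minkowski sums. The number $|\widehat D|$ is translation invariant and is at least the $h$-diameter of $D$. By compactness there is a convex body $F\ni0$ of maximal volume subject to $|\widehat F|=1$. Normalizing $\vol F=1$, we get
\begin{equation}\label{iso}
\vol D\le|\widehat D|^K\quad\text{for all compact convex }D\subset V .
\end{equation}
Put $\Pi=\sum_i[0,1]\ell(\gamma_i)$, $s_l=1.1^l(m-L)$ and $Z=W-\widehat\Pi-s_0\widehat F$, so that $|Z|=0$. To a window $U$ attach the closed convex set $D(U)=\{g\in V:Z+g\le U\}$.

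Fix $l\ge1$ and $y\in V$, and consider the $U\in\U_{l-1}$ for which $D(U)$ fills a proportion at least $2^{-K}$ of $y+s_lF$. Any two of them, $U$ and $U'$, overlap. Indeed, let $D,D'$ be the parts of $y+s_lF$ that they fill. Then \eqref{iso} gives
\[
|U\wedge U'|\ge|\widehat D\wedge\widehat{D'}|
=|\widehat D|+|\widehat{D'}|-|\widehat D\vee\widehat{D'}|
\ge\frac{s_l}2+\frac{s_l}2-s_l=0 .
\]
If there are such windows, let $U_l(y)$ be their join. Each of them is a join of translates of $W$ by elements of $\Lambda$, so $d$ of them suffice to attain the maximum in every coordinate. Hence $U_l(y)\in\U_l$.

Now choose $\beta\in\Phi$, then $g\in\ell(\beta)+\Pi$, and independently $\zeta\in F$, all uniformly. We claim that translation by $w\in V$ with $h(w)\le1.1^Km$ changes the law of $g$ by at most $0.9^K$ in total variation. For the first choice of $\Phi$ this holds because $\ell(\Phi)+\Pi$ lies between the $h$-balls of radii $2^Km\pm L$. For the second, apply Cramer's rule at $K$ primes at which the matrix of valuations of the $\gamma_i$ is invertible. It bounds the coordinates of $w$ in the basis $\ell(\gamma_i)$ by $K!(2L)^Kh(w)$. Since $L\ge K\log2$, the claim follows.

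Put $y_l=g-(s_l-s_0)\zeta$ for $0\le l\le K$. By the claim, in estimating the probability of an event defined by $(y_l,\zeta)$ we may treat $y_l$ and $\zeta$ as independent, at a cost of $0.9^K$. The bodies
\[
F_l=y_l+s_lF=g+s_0F+(s_l-s_0)(F-\zeta)
\]
increase with $l$ and contain the point $o=g+s_0\zeta=y_l+s_l\zeta$. Call $l\ge1$ \emph{bad} if $U_l(y_l)$ is defined and $D(U_l(y_l))$ contains $o$ but fills less than $0.9^K$ of $F_l$. Each $l$ is bad with probability at most $2\cdot0.9^K$.

Suppose that $\beta\in\mathcal B$ and no $l$ is bad. We have $F_0\subset D(\beta W)$. A set that fills $0.9^K$ of $F_{l-1}$ fills more than $2^{-K}$ of $F_l$. By induction, all $U_l(y_l)$ are defined and
\[
\beta W\le U_1(y_1)\le\dots\le U_K(y_K)=:U .
\]
So $g$ belongs to the convex set $D^*=\{g'\in V:g'+s_0F\subset D(U)\}$, which depends only on $y_K$.

Write $s=s_K-s_0\ge1.1^Km/3$, so that $g=y_K+s\zeta$. For $w\in V$, the set $D^*\setminus(D^*-w)$ meets each line parallel to $w$ in a segment no longer than $w$. Its intersection with $y_K+sF$ therefore has volume at most $\vol(sF+[0,w])-\vol(sF)$. By \eqref{iso}, the probability that $g\in D^*$ and $g+w\notin D^*$ is at most $(1+h(w)/s)^K-1+0.9^K$.

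We apply this to the $2K+1$ vectors $\pm(K+1)\ell(\gamma_i)$ and $(K+1)\ell(\delta)$. All the exceptional events together have probability $O(K^3(1.05/1.1)^K)$, which is at most $e^{-K/30}$. Outside them, if $\beta\in\mathcal B$, convexity gives $D^*\supset\ell(\beta)+\Pi+[0,\ell(\delta)]$. Hence
\[
U\ge Z+s_0\widehat F+\ell(\beta)+\widehat\Pi+\ell(\delta)^+=\beta(W\vee\delta W).\qedhere
\]
\end{proof}

The last ingredient combines the box argument of Erd\H os \cite{E} with Han's averaging of entropy over subsets \cite{Ha}. An \emph{$r$-box} is a product set with $r$ factors of cardinality two and all other factors of cardinality one.

\begin{lemma}\label{boxes}
Let $Y_1,\ldots,Y_t$ be random variables, each taking at most $e^A$ values, where $A\ge t$. For each $J\subset\{1,\ldots,t\}$ let $G_J$ be a set of values of $Y_J=(Y_i)_{i\in J}$ that contains no $r$-box. Then
\[
H(Y_1,\ldots,Y_t)\le tA\Big(O_r(t^{-1/4})+\E_J\Pr(Y_J\notin G_J)\Big).
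\]
Here $\#J$ is uniform in $\{1,\ldots,t\}$, and $J$ is uniform given $\#J$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large in terms of $r$. Put $s=\lceil t^{1/4}\rceil$. Let $h_n$ be the average of $H(Y_i\mid Y_J)$ over $\#J=n-1$ and $i\notin J$. Then $A\ge h_1\ge\dots\ge h_t\ge0$, and the entropy to be estimated is $\sum h_n$.

Fix $n\ge s$ and sets $S\subset J$ of cardinalities $s$ and $n$. Let $P$ be the law of $Y_J$. Let $P'$ be the law obtained from $P$ by making the $Y_i$, $i\in S$, conditionally independent given $Y_{J\setminus S}$. The relative entropy of $P$ with respect to $P'$ is
\[
\Delta=\sum_{i\in S}H(Y_i\mid Y_{J\setminus S})-H(Y_S\mid Y_{J\setminus S}).
\]
Its average $\Delta_n$ over $(S,J)$ is at most $s(h_{n-s+1}-h_n)$. Hence $\sum_n\Delta_n\le s^2A$.

For $i\in S$ put $\iota_i=-\log P(Y_i\mid Y_{J\setminus S})$. Let $G'$ be the part of $G_J$ on which at least $r$ of the $\iota_i$ are at least $A/s$. Fix $r$ indices in $S$ and the values of all other coordinates. Let $\pi$ be the conditional $P'$-measure of the part of $G_J$ on which $\iota_i\ge A/s$ at these indices. Take two independent samples of the $r$ coordinates. By $r$ applications of the Cauchy--Schwarz inequality, all $2^r$ mixtures of the two samples lie in this part with probability at least $\pi^{2^r}$. As there is no $r$-box, the samples must then share a value of probability at most $e^{-A/s}$ in some coordinate. So $\pi^{2^r}\le re^{-A/s}$, and
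\[
P'(G')\le s^r(re^{-A/s})^{2^{-r}}\le\exp\big(-A/(2^{r+1}s)\big).
\]
The inequality $P(G')\log(1/P'(G'))\le\Delta+\log2$ now gives $P(G')\le2^{r+1}s(\Delta+1)/A$.

On $G_J\setminus G'$ we have $\sum_{i\in S}\min(\iota_i,A)\le rA$. Also $\E(\iota_i-A)^+\le1$, since $Y_i$ takes at most $e^A$ values. Taking the mean of $s^{-1}\sum_{i\in S}\iota_i$ and averaging over $(S,J)$, we obtain
\[
h_{n-s+1}\le1+\frac{rA}s+2^{r+1}s(\Delta_n+1)+A\,\E_{\#J=n}\Pr(Y_J\notin G_J).
\]
Sum this over $s\le n\le t$, and bound each of the remaining $s-1$ terms $h_n$ by $A$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

If $\Sigma\cap[1,N]$ generates a group of rank $\rho$, its elements are determined by their valuations at $\rho$ primes, so there are at most $(1+\log_2N)^\rho$ of them. Thus \eqref{growth} gives $\rho\ge(\log N)^{\theta/2}$ for large $N$. A greedy choice yields multiplicatively independent $q_1,q_2,\ldots\in\Sigma$ and $B\in\N$ with
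\begin{equation}\label{poly}
\log q_1+\dots+\log q_K\le K^B\qquad(K\ge2).
\end{equation}
In particular \eqref{sparse} holds. \emph{Up to the end of Lemma \ref{step} we use only multiplicative independence and \eqref{sparse}, except where \eqref{poly} is cited.} So this part also applies to Theorem \ref{coprime}.

An atom of an invariant measure has a finite $T_{q_1}$-orbit and is therefore rational. It follows that an ergodic measure with an atom is finitely supported, and that almost all ergodic components of a non-atomic measure are non-atomic. Suppose now that $\Sigma$ is not rigid. We pass to the subsemigroup generated by the $q_i$, then to an ergodic component, and then to its image under a suitable $T_a$. We may thus assume that $\Sigma$ is generated by the $q_i$, and that $\mu$ is an ergodic non-atomic invariant measure with
\[
\hat\mu=\int e(y)\,d\mu(y),\qquad\tau=|\hat\mu|>0 .
\]
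From now on constants may depend on $\tau$ and on the sequence $(q_i)$.

Let $\Gamma$ be the group generated by $\Sigma$. By the Markov--Kakutani theorem there is a $\Gamma$-invariant probability measure $\PP$ on $X$ under which $x(1)$ has law $\mu$. For $\gamma\in\Gamma$, the variable $x(\gamma)$ also has law $\mu$, and $I_{\gamma W}(x)=I_W(\gamma x)$. We put
\[
u_W=\log I_W .
\]
We start with a lower bound, which plays the role of the pigeonhole argument of \cite{EF} and is uniform in the point and in the window.

\begin{lemma}\label{lower}
If $|W|=m$ is large enough, then $I_W\ge(\log m)^9$ everywhere. If \eqref{poly} holds, then moreover $I_W\ge m^{1/(2B)}$.
\end{lemma}

\begin{proof}
Let $W=(c,N)$ and let $z=x-x'$, where $x,x'$ are independent with law $\PP$. Let $K=K(m)$ be maximal with $\sum_{i\le K}\log q_i\le m/2$. Let $\delta$ be a power of $q_1$ with $m\le\log\delta\le2m$, so that $W\vee\delta W\ge(c,N^2)$.

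Apply Lemma \ref{packing} to $q_1,\ldots,q_K$, with the first choice of $\Phi$ and with $\mathcal B$ the set of $\beta$ such that $z$ is small on $\beta W$. By Lemma \ref{basic}(a), $z$ is small on every member of $\U_K$. Since the law of $z$ is $\Gamma$-invariant, the probability that $z$ is small on $(c,N)$ but not on $(c,N^2)$ is at most $e^{-K(m)/30}$.

Now replace $N$ by $N^2,N^4,\ldots$ in turn. As $\mu$ is non-atomic, $z(c)\ne0$ almost surely. Hence
\[
e^{-2I_W}\le\Pr(z\text{ is small on }W)\le\sum_{i\ge0}e^{-K(2^im)/30}.
\]
Finally, \eqref{sparse} gives $K(m)\ge(\frac12\log m)^{10}$ for large $m$, and \eqref{poly} gives $K(m)\ge\lfloor(m/2)^{1/B}\rfloor$.
\end{proof}

\begin{lemma}\label{gap}
There are constants $C_0$ and $r\in\N$ such that the sets
\[
\Phi_j=\Big\{\prod_{i\le j}q_i^{e_i}:0\le e_i\le C_04^{-i}2^j\Big\}
\]
have the following property. If $z\in\T$ has finite order $M$, where $1<M\le e^{2^j}$ and $M$ is coprime to $q_1\cdots q_j$, then $\E_{\beta\in\Phi_j}|\cos\pi\beta z|^r\le\tau/4$.
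\end{lemma}

\begin{proof}
Choose $\tilde z\in X$ with $\tilde z(1)=z$, and put $W_n=(1,e^{2^n})$. For $\beta\in\Phi_j$ we have $\|\beta z\|\ge1/M$, so $\tilde z$ is not small on $\beta W_j$. Fix $K_1>K_0$ with
\[
2\sum_{i\ge0}\exp\big(-\max(K_1,\lfloor i^{1/3}\rfloor)/30\big)\le\tau/8 .
\]
For $n_0\le n<j$ let $K=\max(K_1,\lfloor\min(n,j-n)^{1/3}\rfloor)$, and let $L=\sum_{i\le K}\log q_i=O(e^K)$. If the constants $n_0$ and $C_0$ are large, then $K\le j$, $2^n\ge2L$ and $C_04^{-K}2^j\ge L^{3K}2^n$.

Fix the exponents $e_i$ with $i>K$, and use Lemma \ref{packing} as in the previous proof, now with the second choice of $\Phi$. We find that $\tilde z$ is small on $\beta W_n$ but not on $\beta W_{n+1}$ for a proportion at most $e^{-K/30}$ of $\beta\in\Phi_j$. Summing over $n$, the proportion of $\beta$ with $\|\beta z\|\le\frac14e^{-2^{n_0}}$ is at most $\tau/8$. This is also true, trivially, if $j\le n_0$. It remains to take $r$ large.
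\end{proof}

The sets $\Phi_j$ form a F\o lner sequence, and $\log\max\Phi_j\le C_12^j$ for a constant $C_1$.

The next two lemmas concern the following data. We have a window $W=(c,N)$ with $N\in\N$, positive integers $b,j$, integers $R\ge2$ and $k\ge t\ge2$, and elements $\delta_i=M_i/b_i>1$ of $\Gamma$ for $1\le i\le k$. We assume that each $M_i$ is coprime to the other $M_{i'}$ and to $bb_1\cdots b_kq_1\cdots q_j$, and that
\begin{equation}\label{data}
\log M_i\le2^j\le|W|/R,\qquad I_W\ge100R(t+R\log k).
\end{equation}
For $J\subset\{1,\ldots,k\}$ let $M_J,b_J,\delta_J$ denote the products over $i\in J$, and put
\[
W_J=(c/M_J,NM_J),\qquad c_J=bc/\delta_J .
\]
By \eqref{lattice}, $W_{J\cup\{i\}}=W_J\vee\delta_i^{-1}W_J$ for $i\notin J$. Let $E_i$ be the event $I_{W_{\{i\}}}>(1+4/R)I_W$.

\begin{lemma}\label{few}
We have $\sum_{i\le k}\PP(E_i)\le R$.
\end{lemma}

\begin{proof}
Put $W^J=(cM_J,N/M_J)$ and $W^i=W^{\{i\}}=W\wedge\delta_iW$. If $\#J<R$ and $i\notin J$, then $W^J$ and $W^i$ overlap, with join $W$ and meet $W^{J\cup\{i\}}$. Apply Lemma \ref{basic}(b), with $s=50R\log k$, to all these pairs and to the pairs $W,\delta_iW$. There are at most $3k^R$ pairs, so the exceptional event has probability at most $1/k$. Outside it, induction on $\#J$ gives
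\[
\sum_{i\in J}(I_W-I_{W^i})\le I_W-I_{W^J}+s\,\#J\qquad(\#J\le R).
\]
So all but at most $R-1$ indices satisfy $I_W-I_{W^i}\le I_W/R+s$. For these indices, $I_{W^i}\le I_{\delta_iW}+s$ gives $I_W\le2I_{\delta_iW}+4s$, and then
\[
I_{W\vee\delta_iW}-I_{\delta_iW}\le I_W-I_{W^i}+s\le\frac2RI_{\delta_iW}+4s\le\frac4RI_{\delta_iW}.
\]
By invariance under $\delta_i$, the left side exceeds the right side with probability $\PP(E_i)$. The expected number of indices for which this happens is at most $R-1+k/k$.
\end{proof}

The following estimate is the main step. The factor $t^{-1/4}$ is what we gain from $\tau>0$.

\begin{lemma}\label{step}
Let $Q\subset\{1,\ldots,k\}$ have $t$ elements, and let $\Omega$ be an event disjoint from all $E_i$ with $i\in Q$. Let $\Phi'\subset\N$ be a non-empty finite set of integers coprime to $M_Q$, with $b\max\Phi_j\max\Phi'\le\tau N/10$. Put
\[
\psi(y)=\E_{\beta\in\Phi_j,\,\beta'\in\Phi'}\,e(\beta\beta'y),\qquad
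\varepsilon=\max_{J\subset Q}\PP\Big(\Omega\cap\Big\{|\psi(x(c_J))-\hat\mu|>\frac\tau2\Big\}\Big).
\]
Then, with $C_2$ depending only on $r$,
\[
\E\big[1_\Omega(u_{W_Q}-u_W)\big]\le\frac{4t}R\big(C_2t^{-1/4}+\varepsilon\big).
\]
\end{lemma}

\begin{proof}
Represent points of $\T$ in $[0,1)$, and write $x(c/M_i)=(x(c)+Y_i)/M_i$ with an integer $0\le Y_i<M_i$. Then $x(c/M_J)=(x(c)+Y)/M_J$, where $Y\equiv Y_i\pmod{M_i}$ for $i\in J$. By the Chinese remainder theorem, $\xi_{W_J}$ is generated by $\xi_W$ and $Y_J$.

Fix an atom $\mathcal A$ of $\xi_W$. Since $c_J=bb_J\cdot c/M_J$, there are $y_0\in\T$ and integers $a_i$ coprime to $M_i$, depending on $\mathcal A$ and $J$, such that
\begin{equation}\label{crt}
\Big\|x(c_J)-y_0-\sum_{i\in J}\frac{a_iY_i}{M_i}\Big\|\le\frac b{4N}\qquad(x\in\mathcal A).
\end{equation}
For $J\subset Q$ let $G_J$ be the set of values of $Y_J$ at the points $x\in\mathcal A$ with $|\psi(x(c_J))-\hat\mu|\le\tau/2$.

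We claim that $G_J$ contains no $r$-box. Otherwise, choose one such point $x$ for each vertex of the box. The average of $\psi(x(c_J))$ over these $2^r$ points has modulus at least $\tau/2$. By \eqref{crt}, the points $x(c_J)$ are within $b/(4N)$ of the vertices $y+\sum_{n\le r}\epsilon_nz_n$, $\epsilon\in\{0,1\}^r$, of a cube. Each $z_n$ is non-zero and has order dividing some $M_i$, $i\in Q$. So the same average has modulus at most
\[
\frac{2\pi\tau}{40}+\E_{\beta,\beta'}\prod_{n\le r}|\cos\pi\beta\beta'z_n| .
\]
By H\"older's inequality and Lemma \ref{gap}, applied to the points $\beta'z_n$, this is less than $\tau/2$. The claim follows.

On $\mathcal A$ the number $A=4I_W/R\ge t$ is constant. On $\mathcal A\cap\Omega$ each $Y_i$, $i\in Q$, takes only values whose probability given $\mathcal A$ is at least $e^{-A}$. There are at most $e^A$ such values. If $p=\PP(\Omega\mid\mathcal A)>0$, then
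\[
\E\big[1_\Omega(I_{W_Q}-I_W)\mid\mathcal A\big]\le p\,H(Y_Q\mid\mathcal A\cap\Omega)+p\log(1/p).
\]
The last term is at most $1$, and Lemma \ref{boxes} bounds the entropy. Divide by $I_W$, average over $\mathcal A$, and use $u_{W_Q}-u_W\le(I_{W_Q}-I_W)/I_W$.
\end{proof}

For the rest of this section we assume \eqref{poly}. We will use only a bounded number of $\delta_i$ at a time, so $\PP(E_i)$ will be small but need not tend to zero. The next lemma limits the loss on these events.

\begin{lemma}\label{moment}
There is a constant $C_3$ such that, for every $B'$ and all $m\ge m_0(B')$, the following holds. Let $|W|=m$, let $1\ne\gamma\in\Gamma$ with $h(\gamma)\le(\log m)^{B'}$, and let $\delta\in\gamma^\Z$ with $h(\delta)\le2m$. Then $(u_{W\vee\delta W}-u_W)^+$ has $L^2$ norm at most $C_3$.
\end{lemma}

\begin{proof}
Delete from $(q_i)$ one term that occurs in the factorization of $\gamma$. Let $\Lambda_K$ be the group generated by $\gamma$ and the first $K-1$ remaining terms. It has rank $K$. The primes not dividing these terms give at most two classes of functionals, so $d\le2K^B+3$ in Lemma \ref{packing}. Put
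\[
p_K=\max\big\{\PP(u_{W\vee\delta W}>u_W+K^2):\delta\in\Lambda_K,\ h(\delta)\le1.05^Km\big\}.
\]
It suffices to prove $p_K=O(e^{-K/40})$ for $K\ge K_2$, with $K_2$ and the implied constant depending only on $B$. Counting atoms gives $\PP(I_U>|U|+2+s)\le e^{-s}$ when $|U|\ge0$. Since $u_W\ge0$, it follows that $p_K\le\exp(-e^K)$ for $K>\log m$.

Let $K_2\le K\le\log m$, let $\delta$ attain $p_K$, and let $\Phi=\{\beta\in\Lambda_K:h(\beta)\le2^Km\}$. Elements of $\Lambda_K$ are determined by $K$ valuations, so $\#\Phi\le(2^{K+3}m)^K$. Let $\mathcal W$ be the set of all joins of windows $\beta W$ with $\beta\in\Phi\cup\delta\Phi$. Then
\[
\#\mathcal W\le(2\#\Phi)^d\le\exp\big((\log m)^{O(1)}\big).
\]
Apply Lemma \ref{basic}(b), with $s=m^{1/(2B)}$, to all overlapping pairs in $\mathcal W$. By Lemma \ref{lower}, $I_U\ge s$ for $U\in\mathcal W$. So, outside an event of probability at most $m^{-2}$, all overlapping $U,U'\in\mathcal W$ satisfy
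\begin{equation}\label{rough}
I_{U\vee U'}\le I_U+2I_{U'},\qquad\text{and}\qquad I_U\le2I_{U'}\ \text{ if }U\le U'.
\end{equation}

Fix a point at which \eqref{rough} holds, and an integer $a$. Apply Lemma \ref{packing} to $\mathcal B=\{\beta\in\Phi:a-1<u_{\beta W}\le a\}$. Every $U\in\U_K$ has $u_U\le a+K\log(2d)$. Hence all but $e^{-K/30}\#\Phi$ of the $\beta\in\mathcal B$ satisfy
\[
u_{\beta(W\vee\delta W)}\le a+K\log(2d)+\log2\le u_{\beta W}+K^2 .
\]
We use this for the $O(K^2)$ integers $a$ within $(15K)^2+2$ of $u_W$. Since $1.05^{15}>2$, each $\beta\in\Phi$ is admissible in the definition of $p_{15K}$, and so is $\beta^{-1}$. By \eqref{rough} and invariance,
\[
\PP\big(|u_{\beta W}-u_W|>(15K)^2+1\big)\le2p_{15K}+2m^{-2}.
\]
Averaging over $\beta\in\Phi$ and using invariance again, we conclude that
\[
p_K\le O(K^2e^{-K/30})+2p_{15K}+3m^{-2}.
\]
Iterating until the index exceeds $\log m$ gives the required bound.
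\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first construct pairwise coprime fractions in $\Gamma$. Let $\kappa_1$ be a large integer and $\kappa_{n+1}=\kappa_n^{2B(B+2)}$. We claim that there are $\gamma_n\in\Gamma$ with $\gamma_n>1$ and $h(\gamma_n)\le\kappa_{n+1}$, such that no prime occurring in $\gamma_n$ occurs in $q_1,\ldots,q_{\kappa_n}$ or in $\gamma_1,\ldots,\gamma_{n-1}$. Indeed, by induction and \eqref{poly}, at most $P=\kappa_n^{B+2}$ primes have to be avoided. The $2^{P^2}$ products of subsets of $\{q_1,\ldots,q_{P^2}\}$ have at most $(2P^{2B})^P<2^{P^2}$ different valuation vectors at these primes. We take for $\gamma_n$ the quotient of two products with the same vector.

Call $W=(c,N)$ \emph{admissible} if $N\in\N$ and $bc\in\Gamma$ for some $b\le N$ which is a product of powers of the denominators of the $\gamma_n$. For example, $(1,N)$ is admissible. Fix a large integer $\lambda$ and put
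\[
R=\lambda^3\ge2C_1,\qquad t=\lambda^4,\qquad k=t^3R .
\]
We show that, if $W$ is admissible and $m=|W|$ is large in terms of $\lambda$, then there is an admissible $W''$ with
\begin{equation}\label{iterate}
|W''|\ge\lambda m/4,\qquad\E u_{W''}\le\E u_W+C_4 ,
\end{equation}
where $C_4=2C_3+4C_2+1$ does not depend on $\lambda$.

Let $q$ be a power of $q_1$ with $m\le\log q\le2m$, and put $W'=W\vee qW=(c,Nq)$. Lemma \ref{moment} gives $\E u_{W'}\le\E u_W+C_3$.

Choose $j$ with $m/(2R)<2^j\le m/R$, and let $n$ be minimal with $\kappa_n\ge j$. The heights of $\gamma_{n+1},\ldots,\gamma_{n+k}$ are at most $(\log m)^{B'}$, with $B'$ depending only on $B$ and $k$. So there are positive powers $\delta_i=M_i/b_i$ of $\gamma_{n+i}$, written in lowest terms, with $2^{j-1}\le\log M_i\le2^j$. These data satisfy the assumptions preceding Lemma \ref{few} for the window $W'$; the last part of \eqref{data} comes from Lemma \ref{lower}.

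By Lemma \ref{few} there is a set $Q$ of $t$ indices such that $\bigcup_{i\in Q}E_i$ has probability at most $tR/k=t^{-2}$. Let $\Omega$ be its complement and put $W''=W'_Q$. This window is admissible, with $bb_Q$ in place of $b$. Its size is at least $t2^{j-1}\ge\lambda m/4$.

Apply Lemma \ref{step} with $\Phi'=\{1\}$. This is allowed because $b\max\Phi_j\le Ne^{m/2}\le\tau Nq/10$. As $c_J\in\Gamma$, the variable $x(c_J)$ has law $\mu$. By the mean ergodic theorem, $\varepsilon\to0$ as $m\to\infty$. Since $t^{3/4}=R$, we get
\[
\E[1_\Omega(u_{W''}-u_{W'})]\le4C_2+1 .
\]
On the other hand, $W''$ is reached from $W'$ in $t$ steps of the form $U\mapsto U\vee\delta_i^{-1}U$. By Lemma \ref{moment} and the Cauchy--Schwarz inequality, the complement of $\Omega$ contributes at most $t^{-1}\cdot tC_3$. This proves \eqref{iterate}.

Start from $(1,N)$ with $N$ large and apply \eqref{iterate} $n$ times. We obtain a window $W$ with $|W|\ge(\lambda/4)^n$ and $\E u_W\le C_4n+O(1)$. But Lemma \ref{lower} gives $u_W\ge\frac n{2B}\log(\lambda/4)$. If $\lambda$ was chosen with $\log(\lambda/4)>2BC_4$, this is a contradiction for large $n$.
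\end{proof}

\section{Proof of Theorem \ref{coprime}}

We make the reductions at the start of Section \ref{secmain}, and use Lemmas \ref{lower}--\ref{step}. Since the $q_i$ are pairwise coprime, $t$ and $k$ can now grow with the scale. The lower bound for $I_W$ is weaker, however, so we need to control the sum of the errors $\varepsilon$ in Lemma \ref{step}.

For large integers $l$ put $k(l)=\lceil l^{9.5}\rceil$. By \eqref{sparse}, $\log q_i\le2^{l/2}$ for $i\le2k(l)$. Let
\[
\Theta_l=\Big\{\prod_{i\le2k(l)}q_i^{e_i}:0\le e_i\log q_i\le2^l\Big\}.
\]
Put $l_n=\lfloor100n\log n\rfloor$. For large $n$ we have $2^{l_{n+1}-l_n}\ge l_{n+1}^{60}$, and so $\#(\Theta_{l_n}^{-1}\Theta_{l_{n+1}})\le2\#\Theta_{l_{n+1}}$. Let $l^*$ be the least $l_n$ with $l_n\ge l$. Then $l^*=l+O(\log l)$. By Theorem \ref{pointwise} and the ergodicity of $\mu$,
\begin{equation}\label{ae}
g_l(x):=\E_{\beta\in\Theta_{l^*}}e(x(\beta))\longrightarrow\hat\mu\quad\text{almost surely.}
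\end{equation}

Let $\sigma$ be the spectral measure of the function $e(x(1))$. It is a probability measure on the characters $\chi$ of $\Gamma$. Put
\[
\omega_l(\chi)=\max_{i\le2k(l)}\frac{2^l|\chi(q_i)-1|}{\log q_i},\qquad
Z_l=\{\omega_l<l^{20},\ \omega_{l^*}>l^{-20}\},
\]
and let $i_l(\chi)$ be the least index attaining the maximum. We have $\omega_{l+1}\ge2\omega_l$. So if $\chi\in Z_l\cap Z_{l'}$ with $l<l'$, then $l'\le l+O(\log l)$. Hence $\sum_l\sigma(Z_l)/\log l<\infty$, and Kronecker's lemma gives
\begin{equation}\label{kronecker}
\sum_{l'\le l}\sigma(Z_{l'})=o(\log l).
\end{equation}

We construct a sequence of windows, starting from $(1,N_0)$ with $N_0$ a large integer. Suppose that we have reached $W=(c,N)$, of size $m$, and put $l=\lfloor\log_2m\rfloor$. It will be clear from the construction that $1/c=N/N_0$ is a product of powers of the $q_i$ with $i\le2k(l)$. Put
\[
k=k(l),\qquad t=R=\lceil l^{4.1}\rceil,\qquad b=1,
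\]
and choose $j$ with $m/(2R)<2^j\le m/R$. Then $j\le l$. For $l<i\le l+k$ let $\delta_i=M_i$ be a power of $q_i$ with $2^{j-1}\le\log M_i\le2^j$. Up to the shift of indices, the assumptions preceding Lemma \ref{few} hold. In particular, the last part of \eqref{data} follows from Lemma \ref{lower}, since $R(t+R\log k)=O(l^{8.2}\log l)$.

By Lemma \ref{few} and averaging, we can choose a set $Q$ of $t$ of these indices with
\begin{equation}\label{choice}
\sum_{i\in Q}\PP(E_i)+\sigma\{\chi:i_l(\chi)\in Q\}\le\frac{t(R+1)}k=O(l^{-1.3}).
\end{equation}
The next window is $W_Q$. Its size lies between $5m/4$ and $2m$, so each value of $l$ occurs at most four times.

Let $\Omega$ be the event that at every step none of the $E_i$ with $i\in Q$ occurs, and $|g_l-\hat\mu|\le\tau/4$. By \eqref{ae} and \eqref{choice}, $\PP(\Omega)\ge1/2$ if $N_0$ is large. At each step we apply Lemma \ref{step} with this $\Omega$ and with
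\[
\Phi'=\Big\{\prod_{i\le2k,\ i\notin Q}q_i^{e_i}:0\le e_i\log q_i\le\frac m{10k}\Big\}.
\]
This is allowed because $\max\Phi_j\max\Phi'\le e^{m/2}$. For $J\subset Q$ the spectral theorem gives
\[
\E|\psi(x(c_J))-g_l(x)|^2
=\int\big|\E_{\beta\in\Phi_j,\beta'\in\Phi'}\chi(\beta\beta'c_J)-\E_{\beta\in\Theta_{l^*}}\chi(\beta)\big|^2d\sigma(\chi).
\]

We estimate the integrand for $\chi\notin Z_l$. Suppose first that $\omega_{l^*}(\chi)\le l^{-20}$. Every group element appearing above has the form $\prod_{i\le2k(l^*)}q_i^{e_i}$ with $\sum|e_i|\log q_i=O(k2^{l^*})$. So both averages are $1+O(kl^{-20})$. Suppose next that $\omega_l(\chi)\ge l^{20}$ and $i=i_l(\chi)\notin Q$. Each average then has as a factor the mean of at least $2^l/(10k\log q_i)$ consecutive powers of $\chi(q_i)$. Summing the geometric series shows that both averages are $O(kl^{-20})$. By \eqref{choice} and Chebyshev's inequality,
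\[
\varepsilon=O\big(l^{-1.3}+\sigma(Z_l)\big).
\]

Since $t=R$ and $t^{-1/4}\le l^{-1.02}$, Lemma \ref{step} now yields
\[
\E[1_\Omega(u_{W_Q}-u_W)]\le O\big(l^{-1.02}+\sigma(Z_l)\big).
\]
Sum over the steps and use \eqref{kronecker}. We get $\E[1_\Omega u_W]=o(\log\log|W|)$ along our sequence of windows. But $u_W\ge9\log\log|W|$ by Lemma \ref{lower}, and $\PP(\Omega)\ge1/2$. This contradiction proves the theorem.\qed

\section{Further Discussion}

Our results fall short of Furstenberg's problem. We need infinitely many generators already in Lemmas \ref{lower} and \ref{gap}, where the errors $e^{-K/30}$ are summed over all scales. We also do not know whether, in Theorem \ref{coprime}, pairwise coprimality can be replaced by multiplicative independence.

It is natural to ask next whether every infinite set of primes generates a rigid semigroup. The following construction shows that a positive answer would already say something about finitely generated semigroups.

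Suppose that for every finite set of primes there are finitely supported invariant probability measures that give no mass to $0$ and are arbitrarily close to the point mass at $0$. Put $p_1=2$. Given $p_1,\ldots,p_n$, choose such a measure $\nu_n$ with $\int\|y\|\,d\nu_n(y)\le10^{-n}$. Then choose a new prime $p_{n+1}$ congruent to $1$ modulo the denominators of all atoms of $\nu_1,\ldots,\nu_n$. Every $\nu_n$ is invariant under every $T_{p_i}$, and hence so is the convergent convolution $\nu=\nu_1*\nu_2*\cdots$. Its first Fourier coefficient is non-zero. No $\nu_n$ has an atom of mass greater than $1/2$, since such an atom would be fixed by $T_2$. By L\'evy's continuity criterion for infinite convolutions, $\nu$ is non-atomic.

So, to remove the growth condition from Theorem \ref{coprime} altogether, one must in particular show that for some finite set of primes the non-zero periodic orbits cannot concentrate at $0$.

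\begin{thebibliography}{BLMV}

\bibitem[BLMV]{BLMV} Bourgain, J.; Lindenstrauss, E.; Michel, Ph.; Venkatesh, A. Some effective results for $\times a\times b$. Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.

\bibitem[BJ]{BJ} Burton, P.; Juschenko, K. Rudolph--Johnson without dynamics: endomorphic rigidity on the circle. Preprint (2026), arXiv:2610.07317.

\bibitem[EF]{EF} Einsiedler, M.; Fish, A. Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\T$. Ergodic Theory Dynam. Systems 30 (2010), 151--157.

\bibitem[E]{E} Erd\H os, P. On extremal problems of graphs and generalized graphs. Israel J. Math. 2 (1964), 183--190.

\bibitem[F]{F} Furstenberg, H. Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation. Math. Systems Theory 1 (1967), 1--49.

\bibitem[Ha]{Ha} Han, T. S. Nonnegative entropy measures of multivariate symmetric correlations. Information and Control 36 (1978), 133--156.

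\bibitem[Hoc]{Hoc} Hochman, M. Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy. Preprint (2026), arXiv:2609.21481.

\bibitem[Hos]{Hos} Host, B. Nombres normaux, entropie, translations. Israel J. Math. 91 (1995), 419--428.

\bibitem[Hu]{Hu} Huang, H. Fourier coefficients of $\times p$-invariant measures. arXiv:1606.06078.

\bibitem[J]{J} Johnson, A. S. A. Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers. Israel J. Math. 77 (1992), 211--240.

\bibitem[L]{L} Lindenstrauss, E. Pointwise theorems for amenable groups. Invent. Math. 146 (2001), 259--295.

\bibitem[RS]{RS} Rogers, C. A.; Shephard, G. C. The difference body of a convex body. Arch. Math. 8 (1957), 220--233.

\bibitem[R]{R} Rudolph, D. J. $\times2$ and $\times3$ invariant measures and entropy. Ergodic Theory Dynam. Systems 10 (1990), 395--406.

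\bibitem[S]{S} Sataev, E. A. On measures invariant with respect to polynomial semigroups of circle transformations. Uspehi Mat. Nauk 30 (1975), no. 2, 203--204.

\end{thebibliography}
\end{document}
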